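\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\hyp}{\mathcal H}
\newcommand{\gate}{\mathfrak g}
\newcommand{\fs}{\mathfrak F}
\newcommand{\ha}{\mathfrak a}
\newcommand{\hb}{\mathfrak b}
\newcommand{\FF}{\mathbb F_3}
\newcommand{\nest}{\sqsubseteq}

\begin{document}
\title{Cubical groups that are not hierarchically hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Behrstock, Hagen and Sisto proved that a CAT(0) cube complex with a factor system is hierarchically hyperbolic, and asked whether every cocompactly cubulated group is hierarchically hyperbolic. We prove the converse of their theorem, in all dimensions, for cocompact cube complexes satisfying a branching condition. Every compact nonpositively curved cube complex can be thickened to satisfy this condition without affecting the existence of a factor system.

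We then answer their question in the negative. We give a nonpositively curved square complex, with one vertex and 33 squares, whose fundamental group is not quasi-isometric to any hierarchically hyperbolic space and has neither a universal nor a largest acylindrical action. Its universal cover contains a convex staircase, which disproves a conjecture of Behrstock--Hagen.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hierarchically hyperbolic spaces were introduced in \cite{BHS1} as a common setting for mapping class groups and \emph{cubical groups}, that is, groups acting properly and cocompactly on CAT(0) cube complexes. The cubical half of the theory rests on \cite[Theorem~G]{BHS1}: a CAT(0) cube complex with a \emph{factor system} is a hierarchically hyperbolic space (HHS). A cubical group whose complex has a factor system is then a hierarchically hyperbolic group (HHG). This covers the compact special groups, and Hagen--Susse verified the hypothesis in much greater generality \cite{HS}.

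Shepherd showed that a cocompact cube complex need not have a factor system \cite{She}. This left open whether every cubical group is an HHG \cite[Question~A]{BHS2}, because a hierarchical structure on a group need not come from a given cubulation, or from any cubulation. In this paper we identify a large class of complexes for which factor systems are necessary as well as sufficient, and we show that the answer to the question is no.

\subsection{A converse to the factor system theorem}

\begin{defn}[Thick]\label{defn:thick}
A CAT(0) cube complex $X$ of finite dimension $\nu\geq1$ is \emph{thick} if every edge lies in a $\nu$--cube and, for every hyperplane $A$, the carrier $A\times[0,1]$ extends to a convex subcomplex $A\times T_A$, where $T_A$ is a tree all of whose vertices have valence at least $3$.
\end{defn}

An \emph{infinite ladder} is a pair of sequences of hyperplanes $(A_i)_{i\geq1},(B_i)_{i\geq1}$ such that $A_i$ crosses $B_j$ whenever $i<j$, but $A_j$ does not cross $B_j$ for any $j$.

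\begin{thmi}[Converse theorem]\label{thmi:converse}
Let $G$ act properly and cocompactly on a thick CAT(0) cube complex $X$. The following are equivalent:
\begin{enumerate}
\item $X$ has a factor system;
\item $G$ is a hierarchically hyperbolic group;
\item $G$ is quasi-isometric to a hierarchically hyperbolic space;
\item $X$ contains no infinite ladder.
\end{enumerate}
\end{thmi}

In (3), the hierarchical structure is not assumed to be compatible with the group action or with the cubes. Thickness cannot simply be omitted, since Shepherd's first example is a cubulation of an HHG with no factor system. However, it can always be arranged. In Section~\ref{sec:thickening} we associate to each compact nonpositively curved cube complex $K$ a \emph{thickening} $K^\sharp\supseteq K$ of the same dimension, essentially by tripling every edge.

\begin{cori}[Factor systems are detected by hierarchical hyperbolicity]\label{cori:thickening}
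Let $K$ be a compact connected nonpositively curved cube complex of positive dimension. Then $\widetilde K$ has a factor system if and only if $\pi_1K^\sharp$ is an HHG, if and only if $\pi_1K^\sharp$ is quasi-isometric to an HHS.
\end{cori}

The main step in Theorem~\ref{thmi:converse} is a rigidity statement, which needs no group action.

\begin{thmi}[Uniqueness of the coarse median]\label{thmi:median}
Every coarse median of finite rank on a thick CAT(0) cube complex is at bounded distance from the cubical median.
\end{thmi}

\subsection{The counterexample}

An acylindrical action of $G$ on a hyperbolic space is \emph{universal} if every element which is loxodromic in some such action is loxodromic in this one. A cobounded one is \emph{largest} if it dominates every other cobounded one. A \emph{staircase} is a square complex $\bigcup_{j\geq0}[n_j,\infty)\times[j,j+1]$, where $n_0<n_1<\cdots$ are integers.

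\begin{thmi}[A cubical group with no hierarchy]\label{thmi:example}
Let $G$ be the group with generators $a_i,a_i',b_i,b_i'$, for $i\in\FF$, and the $33$ relations
\[x_h\,y_{h-v}=y_v\,x_{h+v}\qquad(x\in\{a,a'\},\ y\in\{b,b'\},\ h,v\in\FF),\]
where the three relations with $(x,y,h)=(a',b',0)$ are omitted. The universal cover $X$ of the presentation complex is a CAT(0) square complex, and:
\begin{enumerate}
\item $X$ contains a convex staircase;
\item $G$ is not quasi-isometric to any hierarchically hyperbolic space;
\item $G$ has neither a universal nor a largest acylindrical action.
\end{enumerate}
\end{thmi}

Item (2) answers the question from \cite{BHS2}. It also shows that no cubulation of any group quasi-isometric to $G$ has a factor system. Item (1) answers the staircase question recorded in \cite{HS,She}. As explained in \cite{HS}, a convex staircase gives an invisible simplex in the simplicial boundary, so \cite[Conjecture~2.8]{BH} is false. Every HHG has a universal and largest acylindrical action \cite{ABD}, so item (3) gives a second proof that $G$ is not an HHG. This second proof does not use Theorem~\ref{thmi:converse}.

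\subsection{Comparison to earlier work}

The closest result is Shepherd's \cite{She}. Besides a cubulation with no factor system, he constructs one for which the action on the contact graph is not acylindrical. The periodic bands in Section~\ref{sec:acyl} are modelled on that construction. His second group does have a largest acylindrical action, and its cube complex is not thick. We do not decide whether that group is an HHG, and we do not characterize the HHGs among all cubical groups.

The link between factor systems, chains of subcomplexes and orthogonal complements of compact subcomplexes is due to Hagen--Susse \cite{HS}. Proposition~\ref{prop:ladder} is essentially theirs, and we include a proof of the form we need. Fioravanti--Sisto proved that a product of bushy hyperbolic spaces has a unique coarse median structure \cite{FS}. Like them, we start from Bowditch's work on products of $\mathbb R$--trees \cite{Bow18}, but a thick complex need not be a product.

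Known obstructions to hierarchical hyperbolicity include those coming from virtually abelian subgroups \cite{PS,AH} and from the absence of a coarse median \cite{MP}. Ours is of a different kind. Abbott gave a finitely generated group with no universal acylindrical action \cite{Abb}, and a finitely presented group with no largest one appears in \cite{ABO}. We know of no earlier CAT(0) example of either phenomenon. Finally, the linear rule in our presentation is of a type familiar from bireversible automata; see e.g.\ \cite{BDR}.

\section{Background}

Throughout, $X$ is a CAT(0) cube complex of finite dimension $\nu\geq1$. We identify subcomplexes and halfspaces with their vertex sets, and write $d$ for the graph metric and $m$ for the median. Groups act by cubical automorphisms, and \emph{geometric} means proper and cocompact.

\subsection{Convex subcomplexes and parallelism}

For a convex subcomplex $C$, let $\hyp(C)$ be the set of hyperplanes crossing $C$, and let $\gate_C$ be the gate map. For a set $\mathcal A$ of hyperplanes, let $\mathcal A^\perp$ be the set of hyperplanes crossing every member of $\mathcal A$. No hyperplane crosses itself. We use the following standard facts; see \cite[Section~2]{BHS1}, \cite{HS} and \cite{CS}.
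\begin{itemize}
\item[(C1)] $\hyp(\gate_C(C'))=\hyp(C)\cap\hyp(C')$. A convex subcomplex is determined by its set of hyperplanes and any one of its vertices. If the convex subcomplexes $C_i$ share a vertex, then $\hyp(\bigcap C_i)=\bigcap\hyp(C_i)$.
\item[(C2)] The parallel copies of $C$ span a convex subcomplex $C\times C^\perp$, and $\hyp(C^\perp)=\hyp(C)^\perp$. For $x\in C$ we write $C^\perp_x$ for the copy of $C^\perp$ through $x$. If finitely many convex subcomplexes share a vertex, and each hyperplane of each crosses all hyperplanes of the others, then they span a convex product.
\item[(C3)] If two halfspaces meet each other and both meet $C$, then they meet in $C$.
\end{itemize}

A \emph{factor system} is a family of nonempty convex subcomplexes with three properties. It contains $X$ and every nontrivial convex subcomplex parallel to a combinatorial hyperplane. It has \emph{bounded multiplicity}, meaning that each vertex lies in boundedly many members. Finally, if $F,F'$ are members, then so is $\gate_F(F')$, provided its diameter exceeds a fixed constant.

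\begin{lem}\label{lem:cocompact}
Let $G$ act geometrically on $X$, let $C$ be a compact convex subcomplex, and let $x\in C$. Let $G_C$ be the subgroup preserving both halfspaces of each member of $\hyp(C)$. Then $G_C$ preserves $C_x^\perp$ and acts on it geometrically.
\end{lem}

\begin{proof}
The group $G_C$ preserves $C\times C^\perp$ and acts trivially on the first factor. Each vertex $y\in C^\perp$ gives an embedding $\iota_y\colon C\to C\times\{y\}$, and there are finitely many $G$--orbits of cubical embeddings $C\to X$. If $g\iota_y=\iota_{y'}$, then $g\in G_C$ and $g(x,y)=(x,y')$.
\end{proof}

A \emph{block} is a convex subcomplex $T_1\times\dots\times T_\nu$, where each $T_i$ is a tree with all valences at least $3$. A \emph{fibre} is a subcomplex of a block obtained by fixing all but one coordinate.

\begin{lem}\label{lem:fibre}
If $X$ is thick, $A$ is a hyperplane and $z$ is a vertex of $A$, then $\{z\}\times T_A$ is a fibre.
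\end{lem}

\begin{proof}
The edge $\{z\}\times[0,1]$ lies in a $\nu$--cube, with hyperplanes $A=A_1,\dots,A_\nu$. Let $i\neq j$. Each hyperplane of $T_{A_i}$ crosses everything that crosses $A_i$. In particular it crosses $A_j$, and hence it crosses every hyperplane of $T_{A_j}$. Apply (C2) at a vertex of the edge.
\end{proof}

\subsection{Coarse medians}

Let $\mu\colon X^3\to X$ be a coarse median of finite rank in the sense of \cite{Bow13}. After a bounded perturbation, $\mu$ is symmetric and $\mu(a,a,b)=a$. We write $x\approx y$ if $d(x,y)$ is bounded by a constant depending only on $X$ and $\mu$. The definition gives:
\begin{itemize}
\item[(M1)] There is $k\geq1$ with $d(\mu(a,b,c),\mu(a,b,c'))\leq k\,d(c,c')+k$.
\item[(M2)] Any fixed identity which holds in all median algebras holds for $\mu$ up to $\approx$.
\end{itemize}
An identity holds in all median algebras if it holds in $\{0,1\}$, and all identities used below are checked in this way. For example, $x\mapsto\mu(a,b,x)$ is a median homomorphism up to $\approx$.

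A \emph{wall} in a median algebra is a partition into two nonempty convex sets. Any two disjoint nonempty convex sets are separated by a wall \cite{Rol}. The \emph{rank} is the maximal number of pairwise crossing walls. An $\mathbb R$--tree is \emph{furry} if every point has valence at least $3$.

\begin{thm}[Bowditch]\label{thm:bowditch}
\mbox{}
\begin{enumerate}
\item \textup{(\cite[Section~2]{Bow13}, \cite[Section~6]{Bow18}.)} After a bilipschitz change of metric, each asymptotic cone of a coarse median space of finite rank is a complete connected median metric space, whose median is the limit of the coarse median. Its rank is finite and equals the largest dimension of a compact subset.
\item \textup{(\cite[Proposition~4.8]{Bow18}.)} Let $Z$ be a complete median metric space of rank at most $\nu$, and let $D$ be a product of $\nu$ furry $\mathbb R$--trees. A continuous injective map $D\to Z$ with closed image is a median homomorphism with convex image.
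\end{enumerate}
\end{thm}

Applying (1) to $m$ and then to $\mu$, we see that every asymptotic cone of $X$ has rank at most $\nu$ with respect to $\mu$.

\subsection{Hierarchically hyperbolic spaces}

An HHS structure consists of a set of \emph{domains} $U$, with relations of nesting $\nest$, orthogonality $\perp$ and transversality $\pitchfork$, uniformly hyperbolic spaces $\mathcal CU$, and uniformly coarsely Lipschitz maps $\pi_U$ to them. There is a $\nest$--maximal domain, and $\nest$--chains have bounded length. Orthogonal domains are not $\nest$--comparable, and $U\nest W\perp V$ implies $U\perp V$. There is a point $\rho^U_W\in\mathcal CW$ whenever $U\pitchfork W$ or $U$ is properly nested in $W$. Write $d_U(x,y)$ for the distance between $\pi_U(x)$ and $\pi_U(y)$.

HHS structures can be pulled back along quasi-isometries. We use the following properties, which hold for a suitable constant $E$; see \cite[Definition~13.1]{BHS1} and \cite{BHS2}.
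\begin{itemize}
\item[(H1)] For each $\theta$ there is $L$ such that $d(x,y)\geq L$ implies $d_U(x,y)\geq\theta$ for some $U$.
\item[(H2)] If $U\pitchfork V$, then for each $x$, either $\pi_U(x)$ is $E$--close to $\rho^V_U$ or $\pi_V(x)$ is $E$--close to $\rho^U_V$.
\item[(H3)] If $U$ is properly nested in $W$ and $d_U(x,y)>E$, then each geodesic from $\pi_W(x)$ to $\pi_W(y)$ passes $E$--close to $\rho^U_W$.
\item[(H4)] Given $x,y,W$, there are at most $E\,d_W(x,y)+E$ domains, properly nested in $W$, such that each $U$ properly nested in $W$ with $d_U(x,y)>E$ is nested in one of them.
\item[(H5)] Let $U\perp V$. For all $y,z$ there is $x$ with $d_U(x,y)\leq E$ and $d_V(x,z)\leq E$. Also, $\rho^U_W$ and $\rho^V_W$ are $E$--close whenever both are defined \cite[Lemma~1.5]{DHS}.
\item[(H6)] Any two points are joined by a \emph{hierarchy path}: a uniform quasigeodesic whose image in each $\mathcal CU$ is a uniform unparameterized quasigeodesic.
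\item[(H7)] There is a coarse median $\mu$ of finite rank such that $\pi_U(\mu(x,y,z))$ is $E$--close to the centre of the triangle $\pi_U(x),\pi_U(y),\pi_U(z)$ for every $U$ \cite[Theorem~7.3]{BHS2}.
\end{itemize}

\part{The converse theorem}

\section{Ladders and factor systems}

Call a set of hyperplanes \emph{closed} if it has the form $\mathcal A^\perp$. The map $\perp$ is an order-reversing involution on closed sets. Let $\fs(X)$ be the family of nonempty convex subcomplexes $F$ for which $\hyp(F)$ is closed. By (C1), it contains $X$, all vertices, and all parallel copies of combinatorial hyperplanes. It is also closed under gates and under nonempty intersections.

\begin{prop}[cf.\ \cite{HS}]\label{prop:ladder}
Let $G$ act geometrically on $X$. If $X$ contains an infinite ladder, then $\fs(X)$ contains an infinite strictly descending chain and $X$ has no factor system. Otherwise, $\fs(X)$ has bounded multiplicity, so its nontrivial members form a $G$--invariant factor system.
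\end{prop}

\begin{proof}
Let $(A_i),(B_i)$ be an infinite ladder. Regard each $A_i$ as a combinatorial hyperplane, and put $F_1=A_1$ and $F_{j+1}=\gate_{F_j}(A_{j+1})$. Then $\hyp(F_j)=\{A_1,\dots,A_j\}^\perp$ contains $B_l$ for all $l>j$, but does not contain $B_j$. So the $F_j$ are strictly decreasing and unbounded. They would all belong to any factor system, contradicting bounded multiplicity.

Now suppose there is no infinite ladder. Given a chain $\mathcal A_1^\perp\supsetneq\mathcal A_2^\perp\supsetneq\cdots$, we could choose $B_j\in\mathcal A_j^\perp-\mathcal A_{j+1}^\perp$ and $A_j\in\mathcal A_{j+1}$ not crossing $B_j$, and obtain a ladder. Hence closed sets satisfy the descending chain condition. It follows that they satisfy the ascending chain condition, and that each is $\mathcal A^\perp$ for a finite set $\mathcal A$.

We claim that each $F\in\fs(X)$ lies in only finitely many members of $\fs(X)$. Applied to vertices, this proves the proposition, by cocompactness. If the claim fails, choose a counterexample $F$ with $\hyp(F)$ maximal, and fix $x\in F$.

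Write $\hyp(F)=\mathcal A^\perp$ with $\mathcal A$ finite. Each member of $\mathcal A$ crosses $F_x^\perp$, so there is a compact convex $C\subseteq F_x^\perp$ with $x\in C$ and $\mathcal A\subseteq\hyp(C)$. Then $\hyp(C)^\perp=\hyp(F)$, so $F=C^\perp_x$. By Lemma~\ref{lem:cocompact}, $\operatorname{Stab}(F)$ acts cocompactly on $F$. It therefore has finitely many orbits of edges $e$ with exactly one endpoint in $F$.

For such an edge, let $F_e$ be the smallest member of $\fs(X)$ containing $F\cup e$. Every member properly containing $F$ contains some $F_e$. By maximality, each $F_e$ lies in only finitely many members. So we reach a contradiction once we show that each $F_e$ has a finite $\operatorname{Stab}(F)$--orbit.

Write $\hyp(F_e)=\mathcal B^\perp$ with $\mathcal B$ finite. Each $B\in\mathcal B$ crosses all of $\hyp(F)$, so all vertices of $F$ are at the same distance from the carrier of $B$. By local finiteness, $B$ has a finite $\operatorname{Stab}(F)$--orbit. Since $gF_e$ contains $x$ for $g\in\operatorname{Stab}(F)$, it is determined by $g\mathcal B$, and the orbit of $F_e$ is finite.
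\end{proof}

To obstruct hierarchical hyperbolicity, we need ladders in which a single geodesic crosses all the $A_i$.

\begin{defn}[Nested ladder]
A \emph{nested ladder of length $n$} consists of halfspaces $\ha_1\supsetneq\dots\supsetneq\ha_n$ and $\hb_1,\dots,\hb_n$, such that $\ha_j\cap\hb_j=\emptyset$ for all $j$, and the hyperplane of $\ha_i$ crosses the hyperplane of $\hb_j$ whenever $i<j$.
\end{defn}

\begin{lem}[Flipping]\label{lem:flip}
Let $G$ act geometrically on a thick complex $X$. Let $\ha$ be a halfspace with hyperplane $A$, and let $B_1,\dots,B_n$ cross $A$. Then some $f\in G$ preserves both halfspaces of each $B_j$ and satisfies $f(X-\ha)\subseteq\ha$.
\end{lem}

\begin{proof}
In a combinatorial copy of $A$, choose a compact convex subcomplex $C$ which contains a $(\nu-1)$--cube and is crossed by every $B_j$. Let $x\in C$. Then $T=C_x^\perp$ has dimension at most $1$, so it is a tree, and it contains a copy of $T_A$. By Lemma~\ref{lem:cocompact}, $G_C$ acts geometrically on $T$.

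Since $T$ has more than two ends, the endpoint pairs of axes of elements of $G_C$ are dense in $\partial T\times\partial T$. The half-tree $\ha\cap T$ has at least two ends, so it contains the axis of some hyperbolic $f\in G_C$. The subtree $T-\ha$ projects to a single point of this axis, so it is disjoint from its $f$--translate. By (C3), $X-\ha$ is disjoint from $f(X-\ha)$.
\end{proof}

\begin{prop}\label{prop:nested}
Let $G$ act geometrically on a thick complex $X$. If $X$ contains an infinite ladder, then it contains nested ladders of every length.
\end{prop}

\begin{proof}
Let $(A_i),(B_i)$ be the ladder, and note that the $A_i$ are distinct. Choose disjoint halfspaces $\ha_j$ of $A_j$ and $\hb_j$ of $B_j$. For $i<j$, both halfspaces of $A_i$ meet $\hb_j$, and hence meet $X-\ha_j$. So either $A_i$ crosses $A_j$, or $\ha_j\subsetneq\ha_i$, or $\ha_i\cap\ha_j=\emptyset$. By Ramsey's theorem we may assume that the same alternative holds for all $i<j$. The first is excluded by finite dimension, and in the second we are done.

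In the third case, fix $n$. For $i<n$, Lemma~\ref{lem:flip} gives $f_i$ which preserves $\hb_{i+1},\dots,\hb_n$ and satisfies $f_i(X-\ha_i)\subseteq\ha_i$. Put $g_i=f_1\cdots f_{i-1}$, which preserves $\hb_i,\dots,\hb_n$. Then $g_i\ha_i$ is disjoint from $\hb_i$, and $g_iA_i$ crosses $B_j$ for $i<j\leq n$. In particular the hyperplanes $g_iA_i$ are distinct. Finally,
\[g_{i+1}\ha_{i+1}\subseteq g_if_i(X-\ha_i)\subseteq g_i\ha_i.\]
So the halfspaces $g_i\ha_i$ and $\hb_i$ form a nested ladder.
\end{proof}

\section{Coarse medians on thick cube complexes}

In this section we prove Theorem~\ref{thmi:median}. Fix a coarse median $\mu$ of finite rank on $X$. We first control $\mu$ on fibres, then on hyperplanes, and finally on halfspaces.

\subsection{Fibres}

\begin{prop}\label{prop:fibres}
There is a constant $C$ such that, if $a,b$ lie in a common fibre and $x\in X$, then $\mu(a,b,x)$ is within $C$ of the geodesic $[a,b]$. In particular, $\mu(a,b,c)\approx m(a,b,c)$ whenever $a,b,c$ lie in a common fibre.
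\end{prop}

\begin{proof}
The second assertion follows from the first, since $\mu(a,b,c)$ is then close to all three sides of a tripod.

Let $\delta(N)$ be the maximum of $d(\mu(a,b,x),[a,b])$ over all $x\in X$ and all $a,b$ in a common fibre with $d(a,b)\leq N$. This is finite by (M1). Suppose that $r_n=\delta(n)$ tends to infinity. Choose $a_n,b_n,x_n$ realizing $\delta(n)$, and let $w_n=\mu(a_n,b_n,x_n)$. Let $p_n$ be a closest point to $w_n$ on $\gamma_n=[a_n,b_n]$. Order the factors of a block $B_n\supseteq\gamma_n$ so that $\gamma_n$ runs along the first.

\medskip\noindent\textbf{Passing to a limit:} Fix a nonprincipal ultrafilter $\omega$. Let $M$ be the set of all sequences in $X$, with the $[0,\infty]$--valued distance $\lim_\omega d(y_n,y_n')/r_n$, where points at distance $0$ are identified. By (M1) and (M2), $\mu$ makes $M$ a median algebra and is $k$--Lipschitz in each variable. The points at finite distance from a given point form a convex subset of $M$, which we call a \emph{component}. Each component is an asymptotic cone of $X$.

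Denote the limits of our sequences by $a,b,x,w,p,\gamma,B$, and let $Z$ be the component of $p$. Then $d(w,p)=d(w,\gamma)=1$. A nonempty intersection of $B$ with a component is a product of $\nu$ furry $\mathbb R$--trees. By Theorem~\ref{thm:bowditch}, it is $\mu$--convex, and $\mu=m$ on it.

In particular, $\gamma\cap Z$ is convex. Choose a wall $W=\{W^-,W^+\}$ of $M$ with $\gamma\cap Z\subseteq W^-$ and $w\in W^+$. Since $w=\mu(a,b,x)$, one of $a,b$ lies in $W^+$, say $a$. Then $a\notin Z$.

\medskip\noindent\textbf{One direction in each factor:} Fix an integer $\Lambda>2k(k+1)$. For $1\leq j\leq\nu$ we define points $q_j\in W^-$ and $s_j\in W^+$. Let $q_1$ be the point of $\gamma$ at distance $\Lambda$ from $p$ in the direction of $a$, and let $s_1=a$.

For $j\geq2$, the points $p_n$ and $a_n$ have the same $j$th coordinate. Move this coordinate a distance $\Lambda r_n$ in each of three different directions. In the limit we obtain three points with median $p$, and three points with median $a$. At least two of the former lie in $W^-$, and at least two of the latter lie in $W^+$. So some direction moves $p$ to a point $q_j\in W^-$ and moves $a$ to a point $s_j\in W^+$.

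For every $j$, the pair $s_j,q_j$ is a limit of pairs which lie in a common fibre at distance at most $n$. By the definition of $\delta(n)$, the point $\mu(s_j,q_j,p)$ is within $1$ of the limit $[s_j,q_j]$ of the corresponding geodesics. By convexity, it also lies on the arc $[p,q_j]\subseteq B\cap Z$. For each point of this arc, the closest point of $[s_j,q_j]$ is $q_j$. Hence $\mu(s_j,q_j,p)$ is within $1$ of $q_j$. Therefore the point $u_j=\mu(s_j,q_j,w)$ satisfies
\[u_j\in W^+\qquad\text{and}\qquad d(u_j,q_j)\leq k+1.\]

\medskip\noindent\textbf{Too many walls:} The map $\mu(p,q_j,\cdot)\colon Z\to[p,q_j]$ is a $k$--Lipschitz median homomorphism. Cut the arc at its midpoint and pull back, to obtain a wall $W_j$ of $Z$. By the choice of $\Lambda$, the wall $W_j$ separates $\{p,w\}$ from $\{q_j,u_j\}$. Since $p,q_j\in W^-$ and $w,u_j\in W^+$, it crosses $W$ in $Z$. The walls $W_1,\dots,W_\nu$ pairwise cross, because $\mu=m$ on the product $B\cap Z$. So $Z$ has rank at least $\nu+1$, a contradiction.
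\end{proof}

\subsection{Hyperplanes and halfspaces}

Now assume that $X$ is thick. Let $A$ be a hyperplane and let $T=T_A$. Fix a vertex $z_0$ of $A$, and write $q$ for the vertex $(z_0,q)$ of $A\times T$. By Lemma~\ref{lem:fibre}, Proposition~\ref{prop:fibres} applies to every $\{z\}\times T$.

\begin{lem}\label{lem:parallel}
If $a,b\in T$ and $q\in[a,b]$, then $\mu(a,b,(z,q))\approx q$ for all $z\in A$.
\end{lem}

\begin{proof}
Choose $q_1,q_2,q_3\in T$ in three different directions from $q$, with $a\in[q,q_1]$ and $b\in[q,q_2]$, such that each $d(q,q_i)$ is much larger than $d(z,z_0)+1$. Let $Y$ be the tripod they span, and put
\[g(x)=\mu(\mu(q_1,q_2,x),q_3,x).\]
In the median algebra $\{0,1\}$, such a map is either constant or the identity. So (M2) gives
\[g(\mu(x,y,u))\approx\mu(g(x),g(y),g(u)),\qquad \mu(g(a),g(b),x)\approx\mu(g(a),g(b),g(x)).\]
By Proposition~\ref{prop:fibres}, $g$ takes values uniformly close to $Y$, and $g(y)\approx y$ for $y\in Y$. It is also uniformly coarsely Lipschitz. Hence $g(z,q_i)\approx y_i$ for some $y_i$ on the leg $[q,q_i]$.

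Since $(z,q)\approx\mu((z,q_1),(z,q_2),(z,q_3))$, we get $g(z,q)\approx\mu(y_1,y_2,y_3)\approx q$. Thus
\[\mu(a,b,(z,q))\approx\mu(a,b,g(z,q))\approx\mu(a,b,q)\approx q.\qedhere\]
\end{proof}

\begin{lem}\label{lem:halfspace}
If $x,y$ lie in a halfspace $\ha$ and $u\in X$, then $\mu(x,y,u)$ is uniformly close to $\ha$.
\end{lem}

\begin{proof}
Let $A$ be the hyperplane of $\ha$, and let $A_p=A\times\{p\}$ be one of its combinatorial copies. As $s$ runs along a geodesic from $x_0$ to $x_1$, the points $\mu(x_0,x_1,s)$ form a sequence from $x_0$ to $x_1$ with steps of length at most $2k$. Call this the \emph{median path}. If $A$ separates $x_0$ from $x_1$, then the median path passes within $2k$ of $A_p$.

\medskip\noindent\textbf{The hyperplane is quasiconvex:} Choose $a,b\in T$ on opposite sides of $A$, each at distance $\Lambda$ from $p$, and put $\phi=\mu(a,b,\cdot)$. The implied constants in this paragraph do not depend on $\Lambda$. By Lemma~\ref{lem:parallel}, $\phi\approx p$ on $A_p$. If $\phi(x_0)\approx a$, then along the median path from $x_0$ to $a$ we have
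\[\phi(\mu(x_0,a,s))\approx\mu(a,a,\phi(s))=a.\]
For large $\Lambda$, this path therefore stays more than $2k$ from $A_p$, so $x_0$ is on the same side of $A$ as $a$. The same holds with $b$ in place of $a$.

Now let $z,z'\in A$ and $u\in X$, and put $w_q=\mu((z,q),(z',q),u)$ for $q\in T$. By Lemma~\ref{lem:parallel}, $\phi(w_a)\approx a$ and $\phi(w_b)\approx b$. Fix $\Lambda$, depending only on $X$ and $\mu$, so large that this forces $A$ to separate $w_a$ from $w_b$. Both of these points are uniformly close to $w_p$, by (M1). Hence $w_p$ is uniformly close to $A_p$.

\medskip\noindent\textbf{The halfspace is quasiconvex:} Suppose that $w=\mu(x,y,u)\notin\ha$. The median paths from $w$ to $x$ and from $w$ to $y$ contain points $x'=\mu(w,x,s)$ and $y'=\mu(w,y,s')$ within $2k$ of $A_p$. By (M2), $w\approx\mu(x',y',w)$. By the previous step, $w$ is uniformly close to $A_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:median}]
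A halfspace containing $m(x,y,z)$ contains two of $x,y,z$. By Lemma~\ref{lem:halfspace}, it is within a uniform distance $C$ of $\mu(x,y,z)$. So every chain of pairwise disjoint hyperplanes separating $m(x,y,z)$ from $\mu(x,y,z)$ has length at most $C$. By Dilworth's theorem, these two points are at distance at most $\nu C$.
\end{proof}

\section{Ladders in hierarchically hyperbolic spaces}

We first show that, in any HHS, a ladder cannot be built from the domains in which two given points are far apart.

\begin{lem}\label{lem:domains}
For every HHS there are $\theta$ and $N$ such that there do not exist points $x,y$ and domains $U_1,\dots,U_N,V_1,\dots,V_N$ satisfying
\[d_{U_i}(x,y)\geq\theta\ \text{ for all }i,\qquad U_i\perp V_j\ \text{ for }i<j,\qquad U_j\not\perp V_j\ \text{ for all }j.\]
\end{lem}

\begin{proof}
Call such data a \emph{$(\theta,N)$--configuration}. The $U_i$ are distinct, and any subset of the indices gives another configuration. The \emph{level} of a domain $W$ is the largest cardinality of a $\nest$--chain with maximum $W$. We find $\theta_\ell>E$ and $N_\ell$ such that no $(\theta_\ell,N_\ell)$--configuration has all its $U_i$ nested in one domain of level at most $\ell$. The lemma then follows by considering the $\nest$--maximal domain. For $\ell=1$, take $N_1=2$.

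Consider a $(\theta,N)$--configuration with $\theta>E$ and $N\geq2$, in which every $U_i$ is properly nested in a domain $W$ of level $\ell+1$. Since $V_N$ is not orthogonal to $U_N$, it is not orthogonal to $W$. Since $U_1\perp V_N$, the domain $W$ is not nested in $V_N$. So $\rho=\rho^{V_N}_W$ is defined. By (H5), it is $E$--close to $\rho^{U_i}_W$ for all $i<N$.

We now localize as in the proof of \cite[Theorem~14.3]{BHS1}. Let $R$ be large in terms of the HHS constants. By (H3), a hierarchy path from $x$ to $y$ has points projecting within $R$ of $\rho$. Let $x'$ and $y'$ be the first and last such points. If $x'\neq x$, then by the Morse lemma a geodesic from $\pi_W(x)$ to $\pi_W(x')$ stays more than $2E$ from $\rho$. Thus (H3) gives $d_{U_i}(x,x')\leq E$ for $i<N$, and likewise for $y,y'$. So
\[d_W(x',y')\leq2R\qquad\text{and}\qquad d_{U_i}(x',y')\geq\theta-2E\quad(i<N).\]

Put $\theta_{\ell+1}=\theta_\ell+2E$ and $P=\lceil 2ER+E\rceil$, and suppose $\theta\geq\theta_{\ell+1}$. By (H4), each $U_i$ with $i<N$ is nested in one of at most $P$ domains of level at most $\ell$. By induction, $N-1<PN_\ell$. In a general configuration nested in $W$, at most one $U_i$ equals $W$. So $N_{\ell+1}=PN_\ell+2$ works.
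\end{proof}

To pass from hyperplanes to domains, define a \emph{gap} in $X$ to be a pair $\alpha=(\alpha^0,\alpha^1)$ of disjoint halfspaces. Its \emph{width} is $d(\alpha^0,\alpha^1)$.

\begin{lem}\label{lem:gaps}
Suppose that $X$ has an HHS structure whose coarse median is at bounded distance from $m$. For each $\theta>E$ there is $L$ such that we can assign a domain $U_\alpha$ to each gap $\alpha$ of width at least $L$, with the following properties:
\begin{enumerate}
\item $d_{U_\alpha}(x,y)\geq\theta$ whenever $x\in\alpha^0$ and $y\in\alpha^1$;
\item if all four sets $\alpha^i\cap\beta^j$ are nonempty, then $U_\alpha\perp U_\beta$;
\item if $\alpha^0\cup\beta^0=X$, then $U_\alpha\not\perp U_\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta'$ be much larger than $\theta$ and the constants of the structure, and let $L$ be given by (H1) for $\theta'$. Choose $a_0\in\alpha^0$ and $a_1\in\alpha^1$ at minimal distance, and choose $U=U_\alpha$ with $d_U(a_0,a_1)\geq\theta'$.

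For $x\in\alpha^i$, convexity and minimality give $m(a_0,a_1,x)=a_i$. By (H7), closest-point projection to a geodesic $[\pi_U(a_0),\pi_U(a_1)]$ sends $\pi_U(\alpha^i)$ uniformly close to $\pi_U(a_i)$. By hyperbolicity, there is a constant $C$, independent of $\theta'$, such that:
\begin{itemize}
\item[(a)] each geodesic from $\pi_U(\alpha^0)$ to $\pi_U(\alpha^1)$ has length at least $\theta'-C$ and passes within $C$ of $\pi_U(a_0)$;
\item[(b)] a geodesic with endpoints in $\pi_U(\alpha^0)$ is at distance at least $\theta'-C$ from any geodesic with endpoints in $\pi_U(\alpha^1)$.
\end{itemize}
Item (1) follows from (a).

For (2), let $V=U_\beta$ and choose $x_{ij}\in\alpha^i\cap\beta^j$. Suppose $U\pitchfork V$. By (a), some $\pi_U(\alpha^i)$ misses the $E$--ball about $\rho^V_U$, and some $\pi_V(\beta^j)$ misses the $E$--ball about $\rho^U_V$. Then $x_{ij}$ violates (H2).

Suppose instead that $U\nest V$; the case $V\nest U$ is symmetric. For $j=0,1$, consider a geodesic from $\pi_V(x_{0j})$ to $\pi_V(x_{1j})$. If $U\neq V$, both geodesics pass $E$--close to $\rho^U_V$, by (1) and (H3). If $U=V$, both pass $C$--close to $\pi_U(a_0)$, by (a). Either conclusion contradicts (b) for $\beta$. Hence $U\perp V$.

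For (3), suppose $U\perp V$. By (H5), some $x$ projects $E$--close to $\pi_U(\alpha^1)$ in $\mathcal CU$ and $E$--close to $\pi_V(\beta^1)$ in $\mathcal CV$. By (1), $x\notin\alpha^0\cup\beta^0$.
\end{proof}

\begin{prop}\label{prop:obstruction}
If a thick CAT(0) cube complex is quasi-isometric to an HHS, then its nested ladders have bounded length.
\end{prop}

\begin{proof}
Pull the HHS structure back to the complex $X$. By (H7) and Theorem~\ref{thmi:median}, Lemma~\ref{lem:gaps} applies. Take $\theta>E$ and $N$ from Lemma~\ref{lem:domains}, and then an integer $L$ from Lemma~\ref{lem:gaps}. Suppose that $(\ha_i),(\hb_i)$ is a nested ladder of length $n=(N+1)L$.

Let $B_j$ be the hyperplane of $\hb_j$. In $T_{B_j}$, take a geodesic of length $L$ whose first edge crosses $B_j$ into $\hb_j$. Let $\hb_j'\subseteq\hb_j$ be the halfspace entered by its last edge. The hyperplane of $\hb_j'$ crosses everything that crosses $B_j$. For $j\in\{L,2L,\dots,NL\}$, consider the gaps
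\[\alpha_j=(X-\ha_j,\ \ha_{j+L-1}),\qquad\beta_j=(X-\hb_j,\ \hb_j').\]
Each has width at least $L$.

For two such indices $i<j$, we have $i+L-1<j$. So both hyperplanes of $\alpha_i$ cross both hyperplanes of $\beta_j$, and hence $U_{\alpha_i}\perp U_{\beta_j}$. Since $\ha_j\cap\hb_j=\emptyset$, we have $U_{\alpha_j}\not\perp U_{\beta_j}$. Finally, any $x\notin\ha_1$ and $y\in\ha_n$ satisfy $d_{U_{\alpha_j}}(x,y)\geq\theta$ for all $j$. This contradicts Lemma~\ref{lem:domains}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:converse}]
By Proposition~\ref{prop:ladder}, (1) and (4) are equivalent and give a $G$--invariant factor system. This implies (2), by \cite[Theorem~G and Remark~13.2]{BHS1}. Clearly (2) implies (3). Propositions~\ref{prop:nested} and~\ref{prop:obstruction} show that (3) implies (4).
\end{proof}

\part{Examples}

\section{Thickening}\label{sec:thickening}

Let $K$ be a compact connected nonpositively curved cube complex of dimension $\nu\geq1$. Form $K_0$ by gluing a new $\nu$--cube to each edge of $K$, along one edge of the cube. This attaches simplices to the links at single vertices, so $K_0$ is nonpositively curved and $K$ is locally convex in it.

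The \emph{thickening} $K^\sharp$ has the same vertices as $K_0$. A cube of $K^\sharp$ is a cube of $K_0$ together with a label from $\{1,2,3\}$ on each of its coordinate directions. Each link in $K^\sharp$ is obtained from the corresponding link in $K_0$ by replacing every vertex with three pairwise non-adjacent copies, so it is flag. The cubes with all labels equal to $1$ form a locally convex copy of $K_0$.

The universal cover $X^\sharp$ of $K^\sharp$ is thick. Indeed, every edge lies in a $\nu$--cube, so $A^\perp$ is a tree for each combinatorial hyperplane $A$. Given a strip $A\times e$ in $A\times A^\perp$, changing the label of $e$ gives two further strips along each of its sides. So we may take $T_A=A^\perp$.

\begin{proof}[Proof of Corollary~\ref{cori:thickening}]
By Theorem~\ref{thmi:converse} and Proposition~\ref{prop:ladder}, it suffices to show that $\widetilde K$ has an infinite ladder if and only if $X^\sharp$ does. Since $\widetilde K$ is convex in $X^\sharp$, one direction is clear.

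Suppose that $\widetilde K$ has no infinite ladder. Then neither does $X=\widetilde K_0$, because each new hyperplane crosses only $\nu-1$ others. So $\fs(X)$ has bounded multiplicity. Forgetting labels induces a cubical map $\pi\colon X^\sharp\to X$.

Let $F\in\fs(X^\sharp)$, let $x\in F$, and put $C=F_x^\perp$, so that $F=C_x^\perp$. Let $D$ be the convex hull of $\pi(C)$, and let $\bar F=D^\perp_{\pi(x)}\in\fs(X)$. Since $\pi(C)$ is connected, $\hyp(D)$ consists of the hyperplanes dual to edges of $\pi(C)$. We claim that an edge path $\gamma$ starting at $x$ lies in $F$ if and only if $\pi(\gamma)$ lies in $\bar F$.

One direction holds because $\pi$ sends crossing hyperplanes to crossing hyperplanes. Conversely, suppose $\pi(\gamma)$ lies in $\bar F$, and regard $\gamma$ as a subdivided interval. The map $C\times\gamma\to D\times\bar F\subseteq X$, together with the labels on $C$ and $\gamma$, defines a cubical map $C\times\gamma\to K^\sharp$. This lifts to $X^\sharp$, extending the inclusion of $C$ and the path $\gamma$. Hence each hyperplane dual to an edge of $\gamma$ lies in $\hyp(C)^\perp$, and $\gamma$ lies in $F$.

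Thus $F$ is determined by $x$ and $\bar F$. So $\fs(X^\sharp)$ has bounded multiplicity, and by Proposition~\ref{prop:ladder}, $X^\sharp$ has no infinite ladder.
\end{proof}

\section{A square complex containing a staircase}\label{sec:example}

\subsection{The complex}

Let $K^+$ have one vertex, six oriented \emph{horizontal} edges $a_h,a_h'$, and six oriented \emph{vertical} edges $b_v,b_v'$, where $h,v\in\FF$. For each $x\in\{a,a'\}$, $y\in\{b,b'\}$ and $h,v\in\FF$, attach a square with
\[\text{bottom }x_h,\qquad\text{left side }y_v,\qquad\text{top }x_{h+v},\qquad\text{right side }y_{h-v}.\]
Any two of $h,v,h+v,h-v$ determine $h$ and $v$, and can be prescribed freely. So the link of the vertex is a complete bipartite graph: each corner formed by a horizontal and a vertical edge belongs to exactly one square.

Call the three squares with $(x,y,h)=(a',b',0)$ \emph{forbidden}, and let $K$ be obtained from $K^+$ by deleting their interiors. The link of $K$ is a simple bipartite graph, so $K$ is nonpositively curved. It is the presentation complex in Theorem~\ref{thmi:example}. From now on, $X=\widetilde K$ and $G=\pi_1K$.

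Let $K_1$ be the subcomplex of $K$ obtained by omitting the edges $b_v'$ and the squares containing them. Define $K_2$ similarly by omitting the edges $a_h'$. Both are locally convex and have complete bipartite links. So their universal covers are products of two trees \cite{Wis}, embedded convexly in $X$. Put $\Gamma_i=\pi_1K_i\leq G$. Every horizontal word lies in $\Gamma_1$, and every vertical word lies in $\Gamma_2$.

\begin{lem}\label{lem:thick}
The complex $X$ is thick.
\end{lem}

\begin{proof}
Every edge lies in a square. So each combinatorial hyperplane $A$ is a nontrivial tree, and $A^\perp$ is a tree. The edges of $A$ are all horizontal or all vertical.

If they are horizontal, then each parallel copy of $A$ lies in a horizontal fibre of a copy of $\widetilde K_1$. It is therefore adjacent to at least six other parallel copies. If they are vertical, use $\widetilde K_2$ in the same way. So we may take $T_A=A^\perp$.
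\end{proof}

\subsection{Labelled planes}

Let $R$ be a commutative $\FF$--algebra with units $\xi,\eta$ satisfying
\begin{equation}\label{eq:rule}
(\xi+1)(\eta-1)=1,
\end{equation}
and let $\lambda\colon R\to\FF$ be a linear map. For $i,j\in\mathbb Z$, put
\[h(i,j)=\lambda(\xi^i\eta^j),\qquad v(i,j)=\lambda(\xi^i\eta^j(\eta-1)).\]
Then $h(i,j+1)=h(i,j)+v(i,j)$, and \eqref{eq:rule} gives $v(i+1,j)=h(i,j)-v(i,j)$.

Let $Q_{i,j}=[i,i+1]\times[j,j+1]$ be the square of $\mathbb R^2$ in column $i$ and row $j$. Declare an arbitrary set of columns and an arbitrary set of rows to be \emph{primed}. Label the bottom of $Q_{i,j}$ by $a_{h(i,j)}$ and its left side by $b_{v(i,j)}$. Add a prime to the first label if column $i$ is primed, and to the second if row $j$ is primed. This defines a cubical map $\mathbb R^2\to K^+$. The square $Q_{i,j}$ maps to a forbidden square exactly when its row and column are both primed and $h(i,j)=0$.

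\begin{lem}\label{lem:region}
Let $S$ be a simply connected union of squares of a labelled plane, none of them forbidden. Suppose that whenever two edges of $S$ form a corner of a square not in $S$, that square is forbidden. Then $S\to K$ lifts to an embedding of $S$ as a convex subcomplex of $X$.
\end{lem}

\begin{proof}
The map is injective on links. A corner of a forbidden square belongs to no square of $K$, so the image of each link is a full subgraph. Thus $S\to K$ is a local isometry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:example}.(1),(2)]
Take $R=\FF(\xi)$, the field of rational functions, and $\eta=(\xi-1)/(\xi+1)$. Then \eqref{eq:rule} holds.

We choose integers $n_0<n_1<\cdots$ so that the elements $\xi^{n_i}\eta^j$, for $0\leq j\leq i$, are linearly independent over $\FF$. Suppose $n_0,\dots,n_{i-1}$ have been chosen, and let $V$ be the span of the corresponding elements. The powers $1,\eta,\dots,\eta^i$ are independent; let $V'$ be their span. Both $V$ and $V'$ are finite sets, and $\xi$ has infinite order. So $\xi^nV'\cap V=\{0\}$ for all large $n$, and we let $n_i$ be such an $n$.

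By independence, there is $\lambda$ with
\[h(n_i,i)=0,\qquad h(n_i,j)=1\quad\text{for }0\leq j<i.\]
Prime all rows, and prime exactly the columns $n_0,n_1,\dots$. Let $S$ be the staircase formed by the squares $Q_{l,j}$ with $j\geq0$ and $l>n_j$. A square of $S$ in a primed column is some $Q_{n_i,j}$ with $j<i$, so it is not forbidden. The only squares outside $S$ with a corner in $S$, in the sense of Lemma~\ref{lem:region}, are the $Q_{n_j,j}$ with $j\geq1$, and these are forbidden. So $S$ embeds convexly in $X$, which proves (1).

For $j\geq1$, let $A_j$ be the hyperplane running along row $j$ of $S$, and let $B_j$ be the hyperplane running along column $n_j$. Then $A_i$ crosses $B_j$ for $i<j$. The hyperplanes $A_j$ and $B_j$ do not cross in $S$, and hence do not cross in $X$. So $X$ contains an infinite ladder, and (2) follows from Lemma~\ref{lem:thick} and Theorem~\ref{thmi:converse}.
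\end{proof}

\section{Acylindricity}\label{sec:acyl}

We keep the notation of Section~\ref{sec:example}. To prove Theorem~\ref{thmi:example}.(3), we replace the staircase with wide periodic bands. Recall that the \emph{contact graph} has a vertex for each hyperplane, and that two hyperplanes are adjacent if no third one separates them.

\begin{lem}\label{lem:band}
For each $n\geq1$ there is $g_n\in G$ which is loxodromic on the contact graph of $X$ and satisfies $g_n^{\,n}\in\Gamma_1\Gamma_2$.
\end{lem}

\begin{proof}
\textbf{The band:} Let $R=\FF[\xi]/(P)$, where $P=\xi(\xi-1)^{n+1}-(\xi+1)^{n+1}$. Since $P$ has no root in $\FF$, the elements $\xi$ and $\xi\pm1$ are units. The unit $\eta=(\xi-1)/(\xi+1)$ satisfies \eqref{eq:rule}, and $\xi\eta^{n+1}=1$. The elements $1,\xi,\dots,\xi^{n+1}$ form a basis of $R$. Define $\lambda$ by
\[\lambda(1)=\lambda(\xi^{n+1})=0,\qquad\lambda(\xi^i)=1\quad\text{for }1\leq i\leq n.\]

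Prime all columns, and prime exactly the rows $(n+1)j$ with $j\in\mathbb Z$. The labelling is invariant under the translation $\tau$ by $(1,n+1)$. In row $(n+1)j$, the squares in columns $j$ and $j+n+1$ are forbidden, and those between them are not. Let $S$ be the union, over $j\in\mathbb Z$, of:
\begin{itemize}
\item the squares of row $(n+1)j$ in columns $j+1,\dots,j+n$;
\item the squares of the next $n$ rows in columns $j+1,\dots,j+n+1$.
\end{itemize}
The missing squares at the reflex corners of $S$ are exactly the forbidden squares just mentioned. By Lemma~\ref{lem:region}, $S$ embeds convexly in $X$. Identify $X^{(0)}$ with $G$, and choose the embedding so that the vertex $(1,0)$ maps to the identity. Since $\tau$ preserves the labels, some $g_n\in G$ preserves $S$ and acts on it as $\tau$.

The horizontal path from $(1,0)$ to $(n+1,0)$, followed by the vertical path to $(n+1,n(n+1))=\tau^n(1,0)$, lies in $S$. So $g_n^{\,n}$ is a horizontal word followed by a vertical word, and lies in $\Gamma_1\Gamma_2$.

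\medskip\noindent\textbf{The action on the contact graph:} Let $A_j$ be the hyperplane along row $(n+1)j$ of $S$, so that $g_nA_j=A_{j+1}$. The hyperplane $B$ along column $n+1$ separates $A_0$ from $A_{n+1}$ in $S$, and hence in $X$. A hyperplane crossing both $A_0$ and $A_{n+1}$ would therefore cross $B$. This is impossible, since it and $B$ would both be dual to horizontal edges.

Thus the hyperplanes $A_{(n+1)l}$, for $l\in\mathbb Z$, form a chain, and no hyperplane crosses two of them. A path in the contact graph from $A_0$ to $A_{(n+1)l}$ must contain, for each intermediate member of the chain, a vertex which equals or crosses that member. These vertices are distinct. So the distance grows linearly in $l$, and $g_n$ is loxodromic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:example}.(3)]
For a proper action on a CAT(0) cube complex, every element which is loxodromic on the contact graph is WPD \cite[Proposition~5.1]{BHS1}. By \cite[Theorem~1.4]{Osi}, each $g_n$ is therefore loxodromic for some cobounded acylindrical action of $G$ on a hyperbolic space. So every $g_n$ would be loxodromic in a universal action, and also in a largest one.

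Let $G$ act acylindrically on a hyperbolic space $Y$. If $\Gamma_i$ had unbounded orbits, then it would contain a loxodromic element \cite[Theorem~1.1]{Osi}, and this element would be Morse in $\Gamma_i$ \cite{Sis}. But $\Gamma_i$ is quasi-isometric to a product of two unbounded trees, which contains no Morse quasigeodesic line. So $\Gamma_1$ and $\Gamma_2$ have bounded orbits.

Fix $o\in Y$. By Lemma~\ref{lem:band}, there is $D$ with $d_Y(o,g_n^{\,n}o)\leq D$ for all $n$. The stable translation length of $g_n$ on $Y$ is thus at most $D/n$. In an acylindrical action on a hyperbolic space, the stable translation lengths of loxodromic elements are bounded away from zero \cite[Lemma~2.2]{Bow08}. Hence only finitely many of the $g_n$ are loxodromic on $Y$, and the action is neither universal nor largest.
\end{proof}

\end{document}
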